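\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\spec}{{\rm Spec}}
\newcommand{\supp}{{\rm Supp}\,}
\newcommand{\tw}[1]{\langle #1\rangle}

\begin{document}

\title[Additive Chow groups and Lawson homology]{Additive higher Chow groups of projective varieties and Lawson homology}
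\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the additive higher Chow groups of every projective scheme over $\overline{\Q}$ in terms of Lawson homology, for cycles of every dimension, in every degree and for every modulus $m$. Each group is the sum of $m$ copies of the extreme Hodge graded piece of a homotopy group of the space of algebraic cycles. We also determine which holomorphic forms on a smooth projective variety come from global additive cycles. All $2$-forms do so if and only if the Lefschetz standard conjecture holds for the variety in degree $2$.
\end{abstract}

\maketitle

\section*{Introduction}

Bloch and Esnault \cite{BE} introduced additive higher Chow groups in order to describe the infinitesimal part of $K$-theory by algebraic cycles. In the Milnor range these groups consist of differential forms, both for fields \cite{BE, R} and for smooth semi-local algebras \cite{KP2}. Park \cite{P} constructed the wedge product and the exterior derivative on cycles, and proposed to regard the theory as a Hochschild homology made of cycles. For projective varieties, Krishna and Levine \cite{KL} and Krishna and Park \cite{KP1} established the formal properties of the groups, but did not determine them. The analogy with Hochschild homology suggests Hodge cohomology as the answer. This paper shows that the answer is obtained from Hodge cohomology by replacing singular homology with Lawson homology.

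Throughout, $k=\overline{\Q}\subset\mathbb{C}$, and the modulus condition is the sum condition of \cite{BE, R, BS}. In \S1 we recall the additive higher Chow groups $TCH_r(X,n;m)$ and the Lawson homology groups $L_rH_{2r+n}(X)$. The latter are the homotopy groups of the space of $r$-cycles on $X(\mathbb{C})$, and they carry a Hodge filtration $F$. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a projective $k$-scheme, possibly singular. For all $r\in\mathbb{Z}$, $n\geq0$ and $m\geq1$ there is a canonical isomorphism
$$TCH_r(X,n+1;m)\simeq\bigoplus_{j=1}^m\gr^0_F\,L_rH_{2r+n}(X),$$
where the right side is zero for $r<0$.
\end{theorem}

For example, $TCH_r(X,1;m)$ is the group of $r$-cycles modulo algebraic equivalence, tensored with $k^m$. The theorem gives all the groups of a smooth surface explicitly. In higher dimension it reduces their calculation to that of Lawson homology, which is not known in general.

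The proof is an additive version of the method by which Suslin and Voevodsky \cite{SV} computed singular homology with finite coefficients. In \S2 we attach to each cone a complex of presheaves of equidimensional cycles. In \S3 we prove the statement that takes the place of their rigidity theorem: the homology presheaves of this complex are direct sums of presheaves of K\"ahler differentials. In \S4 we use the Hochschild complex to show that forms of positive degree have no $\Ext$ groups with values in $\cO$. It follows that the homology over $k$ is dual to a coherent cohomology group.

In \S5 we apply this duality to the cube itself, and deduce that equidimensional cycles compute $TCH$. Kai and Miyazaki \cite{KM} proved a moving lemma of this kind for affine schemes, in the limit over the modulus. Theorem \ref{main} is proved in \S6.

In \S7 we return to the question of \cite{P} whether differential forms are motivic, now on a projective variety. Let $\rho$ be the map of Bloch and Esnault from additive cycles to forms.

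\begin{theorem}\label{forms}
Let $X$ be smooth, projective and connected, and let $1\leq p\leq\dim X$. The image of
$$\rho:TCH^{p+1}(X,p+1;1)\to H^0(X,\Omega^p_X)$$
is spanned by the forms $\Gamma_*\eta$, where $Y$ is smooth projective of dimension $p$, $\eta\in H^0(Y,\Omega^p_Y)$ and $\Gamma\in CH^p(Y\times X)$. In particular $\rho$ is surjective if the Lefschetz standard conjecture holds for $X$ in degree $p$. For $p=2$ the converse is true.
\end{theorem}

This may be compared with Beilinson's theorem \cite{Be} that Suslin's conjecture on Lawson homology implies the standard conjectures. The hypothesis on $k$ enters through $\Omega^1_{k/\Q}=0$. Without it Theorem \ref{main} already fails for a point, by \cite{BE}, and we do not treat transcendental ground fields.

\section{Additive Chow theory and Lawson homology}

Fix $m\geq1$ and put $e=m+1$. Valuations are trivial on $k$, have arbitrary rank, and are written multiplicatively with divisible value group. A \emph{valued point} of a scheme is a point with values in a valued field. The complex of a cubical abelian group is its quotient by the degenerate part. It is isomorphic to the subcomplex on which all $0$-faces vanish.

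\subsection{Additive higher Chow groups}
In place of the usual coordinates $(t,t_1,\dots,t_n)$ on $\Gm\times(\PP^1\setminus\{1\})^n$ we use $\tau=1/t$ and $x_i=1/(1-t_i)$. The cube becomes $\A^n$, with faces $x_i=0,1$. We count the cube itself as a face. Put $\|x\|=\prod_i\max(1,|x_i|)$.

\begin{definition}
Let $X$ be projective. Let $\cA_n$ be the free abelian group on the integral closed subschemes $V\subset X\times\Gm\times\A^n$ of dimension $r+n$ that meet all faces properly and satisfy
\begin{equation}\label{modulus}
|\tau|^e\leq\|x\|
\end{equation}
for every valuation of $k(V)$. The $n$-th homology of the complex of $\cA_\bullet$ is $TCH_r(X,n+1;m)$. If $X$ has pure dimension $d$, we write $TCH^q=TCH_{d+1-q}$.
\end{definition}

Condition \eqref{modulus} is the valuative form of the inequality $e\{t=0\}\leq\sum_i\{t_i=1\}$ on the normalized closure of $V$. By composing valuations one sees that it holds at all valued points of $V$. We use the same remark for similar inequalities below.

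\begin{lemma}\label{divisible}
$TCH_r(X,n+1;m)$ is a $\Q$-vector space.
\end{lemma}

\begin{proof}
This is the usual action of Witt vectors (\emph{cf.} \cite{R, BCKS}). The ring $\mathbb{Z}[k^\times]$ acts by scaling $\tau$, and $[c]\mapsto1-ct$ maps it onto the $\Q$-algebra $\mathbb{W}_m(k)=1+tk[t]/(t^e)$. Let $f=g+t^eh$ with $f,g\in1+tk[t]$. The curve $g(t)+xt^eh(t)=0$ satisfies \eqref{modulus}. Take the product of a cycle with this curve and multiply the two coordinates $\tau$. This map is proper on the support, as both coordinates are integral over the cube. We get a homotopy between the actions of $f$ and $g$, so the action factors through $\mathbb{W}_m(k)$.
\end{proof}

\subsection{Lawson homology}
Let $\cC=\cC_r(X)$ be the Chow monoid of effective $r$-cycles, a disjoint union of projective schemes. A morphism from a smooth scheme $S$ to $\cC$ is an effective cycle on $S\times X$ that is equidimensional of relative dimension $r$. By definition $L_rH_{2r+n}(X)$ is $\pi_n$ of the group completion of $\cC(\mathbb{C})$; see \cite{F}.

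The $s$-fold bar construction $B^s\cC$ is an increasing union of simplicial projective schemes $B_\nu$, obtained by bounding the total degree. For $s\gg n$ the rational Hurewicz theorem gives $L_rH_{2r+n}(X)_\Q=\varinjlim_\nu H_{n+s}(B_\nu(\mathbb{C}),\Q)$. This is a limit of mixed Hodge structures. It is the structure defined by Friedlander and Mazur \cite{FM}, since homology suspension is a morphism of Hodge structures. By \cite{De, DB, HJ}, the piece $\gr^0_F$ of the de Rham cohomology of $B_\nu$ is the cohomology of $\cO$ in the $h$-topology. Thus the $k$-vector space in Theorem \ref{main} is
\begin{equation}\label{lawson}
\gr^0_F\,L_rH_{2r+n}(X)=\varinjlim_\nu H^{n+s}_h(B_\nu,\cO)^\vee,\qquad s\gg n.
\end{equation}

If $X$ is smooth of dimension $d=r+p$, the cycle map to $H_{2r+n}(X(\mathbb{C}))(-r)$ is a morphism of Hodge structures \cite{FM}. It induces
\begin{equation}\label{cyclemap}
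\gr^0_F\,L_rH_{2r+n}(X)\to H^{p-n}(X,\Omega^p_X).
\end{equation}
For the function field $K$ of $X$ one has $TCH^{p+1}(K,p+1;1)\simeq\Omega^p_K$ by \cite[Theorem 6.4]{BE}. So the target of \eqref{cyclemap} is the natural first guess for $TCH^{p+1}(X,n+1;1)$.

\begin{question}
What are the groups $TCH^{p+1}(X,n+1;m)$, and which global forms on $X$ come from global additive cycles?
\end{question}

Theorems \ref{main} and \ref{forms} answer the two parts of this question.

\section{Cycle complexes associated to cones}

\subsection{Bounded cycles}
A \emph{cone} is a scheme $Y=\spec_{Y_0}\bigoplus_{j\geq0}\mathcal{R}_j$, where $Y_0$ is projective and $\mathcal{R}$ is a finitely generated graded algebra with $\mathcal{R}_0=\cO_{Y_0}$. The multiplicative monoid $\A^1$ acts on $Y$. Put $Y^\circ=Y\setminus Y_0$. For a valued point $y$ of $Y$ let
$$|y|=\max_i|\tau_i(y)|^{1/w_i},$$
where the $\tau_i$ are homogeneous generators of $\mathcal{R}$, of degrees $w_i>0$, near the center of the valuation on $Y_0$. Then $|cy|=|c||y|$. The point has a center on $Y$ if and only if $|y|\leq1$, and on $Y^\circ$ if and only if $|y|=1$.

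\begin{definition}
Let $U\subset Y^\circ$ be a $\Gm$-stable open subset and let $S$ be smooth. Let $Z_r(U)(S)$ be the $\Q$-vector space on the integral closed subschemes of $S\times Y^\circ$ that
\begin{enumerate}
\item dominate a component of $S$, with all nonempty fibers of dimension $r$,
\item lie in $S\times U$, and
\item are \emph{bounded}: $|y|\leq1$ at every valued point with a center on $S$.
\end{enumerate}
\end{definition}

Boundedness means that the closure in $S\times Y$ is proper over $S$. So $Z=Z_r(U)$ is a subpresheaf with transfers of $z_{equi}(Y^\circ,r)_\Q$; see \cite[Lecture 16]{MVW}. Its sections are determined by their generic fibers.

\begin{lemma}\label{growth}
Let $S'\subset S$ be the complement of a divisor with local equation $g$, and let $z\in Z(S')$. Consider the valued points of $\supp z$ with a center on $S$.
\begin{enumerate}
\item There is an integer $M$ such that $|y|\leq|g|^{-M}$ at all these points.
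\item If $|y|<1$ whenever $|g|<1$, then $z$ extends uniquely to $Z(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\supp z$ the $\tau_i$ are integral over $S'\times Y_0$, and the coefficients of their equations have poles of finite order along $g=0$. This gives (1). In (2), $\supp z$ is already closed in $S\times Y^\circ$ and bounded.
\end{proof}

For $g\in\cO(S)$ and $z\in Z(S)$, let $[g]z$ be the cycle obtained by scaling $z$ by $g$ over $\{g\neq0\}$. It lies in $Z(S)$ by the lemma. This action commutes with pull-back, and $[0]=0$. Hence $Z$ is a module over the presheaf of monoid rings
$$W=\Q[\A^1],\qquad W(S)=\Q[(\cO(S),\cdot)].$$
The lemma also shows that for affine $S$
\begin{equation}\label{localize}
Z(S[1/g])=Z(S)\big[\,[g]^{-1}\big].
\end{equation}
An $\A^1$-equivariant morphism of cones $\phi:Y\to Y_1$ induces $\phi_*:Z_0(Y^\circ)\to Z_0(Y_1^\circ)$. One restricts a cycle to $\phi^{-1}(Y_1^\circ)$, where $\phi$ is finite on its support by boundedness, and pushes it forward.

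\subsection{The complex $CZ$}
Let $P=\A^2$, with coordinates $(a,b)$, be a monoid under coordinatewise multiplication. Let $\A^1$ act by $c\star(a,b)=(c^ea,cb)$. Put $\epsilon_0=(0,1)$ and $\epsilon_1=(1,1)$. We think of $x=a/b^e$ as a coordinate of the cube.

A cycle $z\in Z(S\times P)$ is \emph{homogeneous} if its pull-back along $c\,\star$ equals $[c]z$ over $S\times P\times\A^1$. Let $Z^{[n]}(S)\subset Z(S\times P^n)$ consist of the cycles that are homogeneous in each factor $P$. These form a cubical presheaf with transfers, with faces $\epsilon_0^*,\epsilon_1^*$ and degeneracies $z\mapsto[b_i]z$. We write $CZ$ for its complex. Thus $C_0Z=Z$.

An element of $Z^{[n]}(k)$ is determined by its restriction to the \emph{open cube} $\A^n=\{b_1=\dots=b_n=1\}$. There it satisfies $|y|^e\leq\|x\|$. To see this, scale a valued point by elements $b_i$ with $|b_i|^{-e}=\max(1,|x_i|)$ and apply boundedness. In particular, for the cone $X\times\A^1$ with coordinate $\tau$, we have an inclusion of cubical groups
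\begin{equation}\label{inclusion}
Z_r(X\times\Gm)^{[\bullet]}(k)\subset\cA_\bullet\otimes\Q.
\end{equation}

\section{Homology presheaves and K\"ahler differentials}

From now on presheaves are taken on smooth affine $k$-schemes. In this section and the next we fix $Z=Z_r(U)$ and a closed subcone $Y'\subset Y$, possibly empty. Let $Z'\subset Z$ consist of the cycles supported in $Y'$. Put $C=CZ/CZ'$ and $H=H_n(C)$.

\subsection{Two homotopies}

\begin{lemma}\label{homotopy}
Let $w\in C_nZ(S\times P)$ be homogeneous in $P$, with boundary in $CZ'$. Then $\epsilon_0^*w=\epsilon_1^*w$ in $H(S)$.
\end{lemma}

\begin{proof}
The element $w-[b]\epsilon_0^*w$ of $C_{n+1}(S)$ has boundary $\pm(\epsilon_1^*w-\epsilon_0^*w)$.
\end{proof}

\begin{lemma}\label{witt}
$H=\bigoplus_{j=1}^mH^{(j)}$, where $H^{(j)}$ is a presheaf of $\cO$-modules on which $[g]$ acts as $g^j$. Moreover $H^{(j)}(S')=\cO(S')\otimes_{\cO(S)}H^{(j)}(S)$ if $S'$ is a principal open subset or a finite \'etale cover of $S$.
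\end{lemma}

\begin{proof}
A finite correspondence $\Gamma$ from $S$ to $\A^1$ acts on $Z(S)$ by $z\mapsto\Gamma^*([c]z)$, where $c$ is the coordinate of $\A^1$. On a geometric generic fiber $\Gamma=\sum n_i[c_i]$ acts as $\sum n_i[c_i]$. So this is an action of a ring, which passes to $C(S)$. Since $[0]=0$, we may identify $\Gamma$ with $\prod(1-c_it)^{n_i}$, a quotient of two elements of $1+t\cO(S)[t]$.

If $f=g+t^eh$ are two such polynomials, let $g(bt)+at^eh(bt)$ act on a representative of a class in $H(S)$. The result is homogeneous in $P$. By Lemma \ref{homotopy}, $f$ and $g$ act in the same way. Thus the action factors through the surjection
$$\Gamma\mapsto\Big(\sum n_ic_i^{\,j}\Big)_{1\leq j\leq m}\in\cO(S)^m\simeq\mathbb{W}_m(\cO(S)).$$
This gives the decomposition. The assertion on open subsets follows from \eqref{localize}. For a Galois cover with group $G$ the transfers give $H(S)=H(S')^G$, and we apply Galois descent for modules. A general cover is handled through its Galois closure.
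\end{proof}

Call $h(u)\in H(S\times\A^1)$ \emph{additive} if $h(u+v)=h(u)+h(v)$.

\begin{lemma}\label{polynomial}
Every $\alpha\in H(S\times\A^1)$ is a finite sum $\alpha(u)=\alpha(0)+\sum_{i\geq1}h_i(u^i)$ with $h_i$ additive.
\end{lemma}

\begin{proof}
Represent $\alpha$ by $z$. By Lemma \ref{growth}(1) there is $M\geq1$ with $|y|\leq\max(1,|u|)^M$ at the valued points of $\supp z$ with a center on $S\times P^n$. Put $N=eM$.

Let $S'\to S$ be a morphism with $S'$ connected. Let $f,g\in\cO(S')[u]$ be monic of the same degree $d$, with $\deg(f-g)<d-N$. The equation $f+x(g-f)=0$ defines a finite correspondence $\Gamma$ from $S'\times\A^1_x$ to $S\times\A^1_u$. On it, $|u|>1$ implies $|u|^{N+1}\leq|x|$. Substitute $x=a/b^e$ and put $w=[b]\Gamma^*z$, a homogeneous cycle defined over $b\neq0$. At the valued points of its support with a center on $S'\times P\times P^n$ we have
$$|y|\leq|b|\cdot|b|^{-eM/(N+1)}=|b|^{1/(N+1)}.$$
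So $w$ extends over $b=0$ by Lemma \ref{growth}(2). By Lemma \ref{homotopy}, the pull-backs of $\alpha$ along the correspondences $f=0$ and $g=0$ agree.

The condition on $f$ and $g$ says that their roots have the same first $N$ power sums. Hence the map ${\rm Cor}(S',\A^1)_\Q\to H(S')$ defined by $\alpha$ factors through the surjection onto $\Q\oplus\cO(S')^N$ given by the degree and these power sums. The factorization is additive and natural in $S'$. Evaluate it on the graph of $u$.
\end{proof}

\subsection{The structure theorem}
Write $\Omega^l$ for the presheaf $\Omega^l_{-/k}=\Omega^l_{-/\Q}$. The first calculation in the next proof is related to the computation of $\mathbb{G}_a\otimes\mathbb{G}_a$ as a reciprocity sheaf in \cite{RSY}.

\begin{theorem}\label{structure}
Let $T=H^{(j)}$ and $T_l=\Hom_\cO(\Omega^l,T)$. Then the evaluation map $\theta:\bigoplus_{l\geq0}T_l\otimes_k\Omega^l\to T$ is an isomorphism.
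\end{theorem}

\begin{proof}
By Lemma \ref{polynomial}, the substitution $u\mapsto2u$ is diagonalizable on $T(S\times\A^1)$. Its eigenvectors with eigenvalue $2^i$, $i\geq1$, are the elements $h(u^i)$ with $h$ additive.

Let $h$ be additive. Then $uh(u)$ has eigenvalue $4$, so $2uh(u)=h'(u^2)$ with $h'$ additive. Polarization gives $h'(uv)=uh(v)+vh(u)$, and $v=1$ gives $h'(u)=h(u)+uh(1)$. These two formulas say that $h(u)-uh(1)$ is a derivation in $u$.

Let $D(u,v)$ be a derivation in each variable. Again $D(u,u)=h'(u^2)$, so $D(u,v)+D(v,u)=2h'(uv)$. Setting $v=1$ shows that $h'=0$. Thus $D$ is alternating.

Apply the eigenspace decomposition to each coordinate of $\A^d$. We find that $T(\A^d)$ is spanned by values of multi-additive elements at powers of the coordinates. By the two preceding paragraphs, these are $\cO$-linear combinations of values of alternating multi-derivations. An alternating derivation in $l$ variables is an element of $T_l$. So $\theta$ is surjective on $\A^d$.

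The kernel of $\theta$ on $\A^d$ is a submodule of a free $k[u_1,\dots,u_d]$-module and is stable under translations. So it is generated by elements with constant coefficients. It is also stable under the diagonal torus, so it is generated by elements $\lambda\otimes du_{i_1}\wedge\dots\wedge du_{i_l}$. But $\lambda\in T_l$ is determined by its value on this form. Hence $\theta$ is bijective on $\A^d$.

For a closed point of a smooth affine variety of dimension $d$, a general linear projection to $\A^d$ is finite, and is \'etale along the fiber through that point. So the point has a principal neighborhood that is finite \'etale over a principal open subset of $\A^d$. Lemma \ref{witt} finishes the proof.
\end{proof}

\section{A duality theorem}

For a presheaf of $\cO$-modules $T$, let $T\tw{j}$ be the $W$-module on which $[g]$ acts as $g^j$. Fix a $k$-vector space $\Lambda$ and put $G=\cO\otimes_k\Lambda$. We write $\Ext$ for extensions of presheaves of $\Q$-vector spaces, and $\Ext_W$ for extensions of $W$-modules. The bar resolution gives
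\begin{equation}\label{bar}
R\Hom_W(M,G\tw{j})={\rm Tot}\,R\Hom(\Q[\A^\bullet]\otimes M,G).
\end{equation}

\subsection{Some extension groups}
Let $R\supset k$ be a valuation ring with algebraically closed fraction field. By local uniformization \cite{Z} it is a filtered union of smooth $k$-algebras. So a presheaf $M$ has a stalk $M(R)$, which is exact in $M$. We call a map a \emph{local isomorphism} if it is bijective on all these stalks.

\begin{lemma}\label{hdescent}
\begin{enumerate}
\item A local isomorphism induces isomorphisms on $\Ext^*(-,G)$, and on $\Ext_W^*(-,G\tw{j})$ if it is $W$-linear.
\item If $Y$ is separated of finite type, then $\Ext^i(\Q[Y],G)=H^i_h(Y,\cO)\otimes\Lambda$. If the monoid $\A^1$ acts on $Y$, then $\Ext_W^i(\Q[Y],G\tw{j})$ is the part of weight $j$ of this group.
\end{enumerate}
\end{lemma}

\begin{proof}
The rings $R$ form a conservative family of points of the $h$-topology \cite{GK}. The left adjoint $M\mapsto M_h$ of the restriction of $h$-sheaves preserves stalks, so it is exact. For smooth $S$ one has $H^i_h(S,\cO)=H^i(S,\cO)$ by \cite[Theorem 3]{HJ}. Hence an injective resolution of $G_h$ restricts to an injective resolution of $G$, and $\Ext^i(M,G)=\Ext^i_h(M_h,G_h)$. The assertions on $\Ext_W$ follow from \eqref{bar}. In (2), its rows become cobar complexes over the coalgebra $k[c]$, whose comodules are graded vector spaces.
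\end{proof}

If $A$ is a presheaf of commutative monoids with group completion $A^+$, then $B^sA$ is objectwise a $K(A^+,s)$. So the natural map
\begin{equation}\label{stable}
\widetilde{\Q}[B^sA]\to A^+_\Q[s]
\end{equation}
is an isomorphism on homology in degrees less than $2s$.

\begin{lemma}\label{hochschild}
For $i,j\geq1$, the complex $R\Hom_W(\Omega^l\tw{i},G\tw{j})$ is $\Lambda$ in degree zero if $l=0$ and $i=j$. Otherwise it vanishes.
\end{lemma}

\begin{proof}
The cosimplicial ring $\cO(B^s\mathbb{G}_a)$ is the symmetric algebra on a cosimplicial vector space with cohomology $k[-s]$. Its reduced cohomology in degrees less than $2s$ is therefore $k[-s]$. Apply \eqref{stable} to each factor of $\cO^{\otimes q}$, the tensor power over $\Q$, and let $s$ grow. We obtain
$$R\Hom(\Q[S]\otimes\cO^{\otimes q},G)=\cO(S)\otimes\Lambda,$$
generated by the multiplication map. By \eqref{bar}, $R\Hom_W(\cO\tw{i}\otimes\cO^{\otimes q},G\tw{j})$ is $\Lambda$ if $i=j$ and is zero otherwise.

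Now consider the Hochschild complex $\cO\tw{i}\otimes\cO^{\otimes\bullet}$. All its face maps induce the identity on $\Lambda$. So its $R\Hom_W$ into $G\tw{j}$ equals that of its zeroth term. By the Hochschild--Kostant--Rosenberg theorem \cite[\S3.4]{Lo}, this complex is naturally and $\cO$-linearly quasi-isomorphic to $\bigoplus_l\Omega^l\tw{i}[l]$. Hence the summands with $l>0$ contribute zero.
\end{proof}

\begin{lemma}\label{contractible}
$R\Hom_W(C_n,G\tw{j})=0$ for $n\geq1$ and $1\leq j\leq m$.
\end{lemma}

\begin{proof}
Let $J=\Q[P]/\Q[\{a=0\}]$. It is a $W$-algebra through $c\mapsto(c^e,c)$. A function of weight $j<e$ on $S\times P$ does not involve $a$. So $R\Hom_W(J\otimes\Q[S],G\tw{j})=0$ by Lemma \ref{hdescent}(2). Resolving a $W$-module $M$ by sums of modules $W\otimes\Q[S]$, we get $R\Hom_W(J\otimes^L_WM,G\tw{j})=0$.

Regard $C_nZ$ as the group of cycles with vanishing $\epsilon_0$-faces. The monoid $P$ acts on it by multiplication on the first factor of $P^n$. By homogeneity $(c^e,c)$ acts as $[c]$, and $(0,c)=c\star\epsilon_0$ acts as zero. Thus $C_n$ is a $J$-module, and so it is a retract of $J\otimes_W^LC_n$.
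\end{proof}

\subsection{Duality}

\begin{theorem}\label{duality}
For $1\leq j\leq m$ there is an isomorphism
$$\Hom_k\big(H_n(C)^{(j)}(k),\Lambda\big)\simeq\Ext^n_W(Z/Z',G\tw{j}).$$
It is natural in $\Lambda$ and compatible with the push-forward maps of \S2.
\end{theorem}

\begin{proof}
By Lemma \ref{contractible} the right side is $\Ext^n_W(C,G\tw{j})$. By Theorem \ref{structure} and Lemma \ref{hochschild}, $\Ext^i_W(H_q(C),G\tw{j})$ vanishes for $i>0$. For $i=0$, evaluation at $\spec\,k$ identifies it with $\Hom_k(H_q(C)^{(j)}(k),\Lambda)$. So the hyperext spectral sequence degenerates to the stated isomorphism.
\end{proof}

For $r=0$ the right side is explicit. We allow fractional divisors, as in \cite{KoM}.

\begin{proposition}\label{zero}
Let $\Pi$ be smooth projective, $E$ a $\Q$-divisor, and $D,\Delta$ reduced divisors. Suppose that $D$, $\Delta$ and the fractional part of $E$ together have simple normal crossings, and that $\Delta$ shares no component with the other two. Let $Y=\spec_\Pi\bigoplus_j\cO(\lfloor jE\rfloor)$, let $U$ be the part of $Y^\circ$ over $\Pi\setminus D$, and let $Y'=Y|_\Delta$. Then for $Z=Z_0(U)$ and $j\geq1$,
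$$\Ext^n_W(Z/Z',\cO\tw{j})=H^n(\Pi,\cO(\lfloor jE\rfloor-\Delta)).$$
Push-forward of cycles corresponds to pull-back of functions on the cones.
\end{proposition}

\begin{proof}
For rational $\delta>0$ let $Y_\delta$ be the cone of $E+\delta D$. Its norm is $|y|/|g|^\delta$, where $g$ is a local equation of $D$. For $0\leq\delta'<\delta$, the natural map to the cone of $E+\delta'D$ sends the part over $D$ into the zero section. Taking graphs, we obtain
$$\varinjlim_{\delta\to0}\ \Q[Y_\delta]/\Q[\Pi]\to Z.$$

We claim that this is a local isomorphism. Let $K$ be the fraction field of $R$. The left stalk has as a basis the points $y\in U(K)$ with $|y|\leq|g|^\delta$ for some $\delta>0$. The right stalk embeds in $\Q[U(K)]$. Let $y$ occur in one of its elements. Then $|y|=|\ell|$ for some $\ell\in R$, and $y$ extends to a map from $\spec\,R$ into $U\cup\Pi$. So every prime containing $g$ contains $\ell$. Hence $\ell^N\in(g)$ for some $N$, which proves the claim. The same argument applies over $\Delta$.

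Locally $Y_\delta$ and $Y_\delta|_\Delta$ are finite quotients of a smooth variety and of a normal crossings variety. Such schemes are Du Bois \cite{DB}, so the $h$-cohomology of $\cO$ is its Zariski cohomology \cite{HJ}. The part of weight $j$ of the relative cohomology is $H^n(\Pi,\cO(\lfloor jE+j\delta D\rfloor-\Delta))$. For small $\delta$ we have $\lfloor jE+j\delta D\rfloor=\lfloor jE\rfloor$. Now apply Lemma \ref{hdescent}.
\end{proof}

\section{A moving lemma}

In this section $Z=Z_r(X\times\Gm)$ with $X$ projective.

\begin{theorem}\label{moving}
The inclusion \eqref{inclusion} induces a quasi-isomorphism of complexes.
\end{theorem}

Both cubical groups are stable under the symmetries of the cube and under the connection $(x,x')\mapsto xx'$, which comes from the multiplication of $P$. So the homology of their quotient is computed by the subcomplex on which all faces but one vanish \cite[Lemma 1.6]{Le}. This is the reduced complex used in \cite{P}. The two groups agree in degree zero.

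We therefore fix $n\geq1$ and $z\in\cA_n\otimes\Q$ all of whose faces of codimension one lie in $Z^{[n-1]}(k)$. We must show that $z$ is homologous to an element of $Z^{[n]}(k)$. We will move the identity map of the cube and then pull back $z$.

\subsection{Correspondences into the cube}
Let
$$Q_n=\spec\,k\big[\sigma,\ \sigma^e\textstyle\prod_{i\in I}x_i\ (I\subset\{1,\dots,n\})\big].$$
This is a normal cone over a point, with $|y|^e=|\sigma|^e\|x\|$. It contains $\Gm\times\A^n$ as an open subset. The formulas $\sigma=\prod b_i$ and $x_i=a_i/b_i^e$ present $Q_n$ as the quotient of $P^n$ by the torus $\{\prod c_i=1\}$. Over $Q_n^\circ$ this is a geometric quotient. The graph of the quotient map defines an element ${\rm id}\in Z_0(Q_n^\circ)^{[n]}(k)$. Each face $F$ of $\A^n$ gives a closed subcone $Q_F\simeq Q_{\dim F}$.

Let $B\subset\A^n$ be the constructible set over which the fiber of $\supp z$ is nonempty of dimension greater than $r$. Since $z$ meets faces properly, $B$ contains the generic point of no face.

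Let $\cN=CZ_0(Q_n^\circ)(k)$. It has a basis of irreducible cycles. We define subcomplexes $\cM''\subset\cM'\subset\cM\subset\cN$ by the following conditions on an irreducible cycle $\Gamma\subset P^q\times Q_n^\circ$.
\begin{enumerate}
\item[$\cM$:] Over the open cube $\A^q$, $\Gamma$ lies in $\Gm\times\A^n$.
\item[$\cM'$:] In addition, $\dim(\Gamma|_{F}\times_{\A^n}\supp z)\leq r+\dim F$ for each face $F$ of $\A^q$.
\item[$\cM''$:] Over all of $P^q$, $\Gamma$ lies in $\Gm\times(\A^n\setminus B)$.
\end{enumerate}
Note that ${\rm id}\in\cM'$. A subscript $\partial$ denotes the subcomplex of cycles supported on the cones $Q_F$ of the proper faces.

For $\Gamma\in\cM'_q$, pull back $\Gamma|_{\A^q}\times z$ along the diagonal of $\A^n$. Push the result forward to $X\times\Gm\times\A^q$, using $\sigma\tau$ as the coordinate on $\Gm$. Call this cycle $\Gamma^*z$.

\begin{lemma}\label{pullback}
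The map $\Gamma\mapsto\Gamma^*z$ is a well-defined chain map from $\cM'$ to the complex of $\cA_\bullet\otimes\Q$, with ${\rm id}^*z=z$. It sends $\cM''$ and $\cM'_\partial$ into $CZ(k)$.
\end{lemma}

\begin{proof}
Let $\widehat{z}\subset Q_n^\circ\times X\times\Gm$ be the closure of the image of $\Gm\times\supp z$, with last coordinate $\tau'=\sigma\tau$. By \eqref{modulus} we have $|\tau'|\leq|y|$ on $\widehat{z}$. Consider the projection
$$\Gamma\times_{Q_n^\circ}\widehat{z}\to P^q\times X\times\Gm.$$
At a valued point with a center on the target, $1=|\tau'|\leq|y|\leq1$. So $y$ has a center on $Q_n^\circ$, and the projection is proper. Its image $\Theta$ is closed, bounded and homogeneous.

Restricting to the open cube, we see that the push-forward defining $\Gamma^*z$ is proper and satisfies \eqref{modulus}. The condition defining $\cM'$ makes all the intersections proper. Compatibility with faces follows from the commutativity of Gysin maps with each other and with proper push-forward.

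If the fibers of $\widehat{z}$ over the image of $\Gamma$ have dimension at most $r$, the same is true of $\Theta$ over $P^q$. Then $\Gamma^*z\in Z^{[q]}(k)$. This applies to $\Gamma\in\cM''$. If $\Gamma$ is supported on $Q_F$ with $F$ of codimension one, then $\Gamma^*z=\Gamma^*(z|_F)$ and $z|_F\in Z^{[n-1]}(k)$. The fibers of $\widehat{z|_F}$ over $Q_F^\circ$ are, up to scaling, fibers of this equidimensional cycle over $P^{n-1}$. So the same argument applies.
\end{proof}

The next proof uses generic translation, as in \cite{Bl}. To keep the modulus, we translate along a curve on which different coordinates have their poles at different points.

\begin{lemma}\label{translate}
$\cM'/\cM'_\partial\to\cN/\cN_\partial$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
All the subcomplexes are spanned by subsets of a basis. By Mayer--Vietoris it suffices to compare the cycles supported on a single $Q_F$. We will use only the inequality $\dim(\supp z)|_F\leq r+\dim F$, so we may take $F=\A^n$. For a vertex there is nothing to prove.

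Let $f:\Sigma\to\A^1$ be a finite map from a smooth connected curve. Let $\psi:\Sigma\times\A^n\to\A^n$ be a morphism with
\begin{equation}\label{slope}
\|\psi(s,x)\|\leq\max(1,|f(s)|)\,\|x\|.
\end{equation}
Let $\widetilde{P}$ be the normalization of $P$ in the extension $f(s)=a/b^e$. By \eqref{slope} and normality, $(\sigma,x)\mapsto(b\sigma,\psi(s,x))$ extends to a morphism $\widetilde{P}\times Q_n\to Q_n$. Pushing $\widetilde{P}\times\Gamma$ forward to $P\times P^q\times Q_n^\circ$ gives a homotopy on $\cN$, preserving $\cM$, between
$$\sum_{f(s)=0}\psi(s,-)_*\quad\mbox{and}\quad\sum_{f(s)=1}\psi(s,-)_*.$$
The sums are taken with multiplicities.

First take $f(s)=s$ and $\psi(s,x)=(x_1,\dots,x_{n-1},sx_n)$, and repeat with the other coordinates. This contracts both $\cM$ and $\cN$ onto the complex of a vertex. So $\cM\to\cN$ is a quasi-isomorphism.

Next take $\Sigma=\PP^1\setminus\{1,\dots,n\}$, a point $v\in k^n$, and
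$$f(s)=\sum_{i=1}^n\frac{s}{s-i},\qquad\psi(s,x)_i=x_i+\frac{v_is}{s-i}.$$
Then \eqref{slope} holds. Since $0$ is a simple zero of $f$, the identity is homotopic to a signed sum of translations $\psi(s,-)$ with $s\neq0$. Let $\Gamma\in\cM_q$ and let $F$ be a face of $\A^q$. For $s\neq0$ the equation $\psi(s,x)=x'$ determines $v$. So its solutions in $\A^n_v\times(\Sigma\setminus0)\times\Gamma|_F\times\supp z$ form a set of dimension at most $1+\dim F+r+n$. For general $v$ the fiber has dimension at most $1+\dim F+r$, and at most $\dim F+r$ over each of finitely many prescribed $s\neq0$.

Thus, for finitely many given $\Gamma$ and general $v$, the translates lie in $\cM'$. The homotopy also lies in $\cM'$ when $\Gamma$ does. Hence $\cM/\cM'$ is acyclic.
\end{proof}

\subsection{Avoiding the bad set}
The class of the identity is detected by a logarithmic form, as in the polar homology of \cite{KRT}. Put
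\begin{equation}\label{omega}
\omega=\bigwedge_id\log t_i=\bigwedge_i\frac{dx_i}{x_i(x_i-1)}.
\end{equation}

\begin{lemma}\label{avoid}
$H_n(\cM''/\cM''_\partial)\to H_n(\cN/\cN_\partial)$ is surjective.
\end{lemma}

\begin{proof}
On $(\PP^1)^n$ let $I=\sum_i\{x_i=\infty\}$ and $\Delta_0=\sum_i(\{x_i=0\}+\{x_i=1\})$. Stratify $(\PP^1)^n$ by finitely many irreducible locally closed sets, so that $B$, $I$, $\Delta_0$ and the closures of strata are unions of strata. Call a stratum \emph{bad} if it lies in $B\cup I$. Choose a birational morphism $\pi:\Pi\to(\PP^1)^n$ with $\Pi$ smooth projective, such that the preimages of the closures of the non-dense strata are divisors whose union has simple normal crossings.

The \emph{type} of a component of this union is the stratum containing the image of its generic point. Let $D$ be the sum of the components of bad type, and let $\Delta$ be the sum of the other components over $\Delta_0$. A point over a non-dense stratum $A$ lies on a component of $\pi^{-1}(\overline{A})$. Its type $A'$ satisfies $A'\subset\overline{A}$ and $A\subset\overline{A'}$, so $A'=A$. Hence $\pi(\Pi\setminus D)\subset\A^n\setminus B$.

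Let $E=\pi^*I/e$, and let $C$ be the relative complex attached to $(\Pi,E,D,\Delta)$ in Proposition \ref{zero}. The cone $Q_n$ is obtained from the cone of $((\PP^1)^n,I/e)$ by contracting the zero section, which changes neither $Y^\circ$ nor the norm. So $\cN/\cN_\partial$ is the complex over $k$ attached to $((\PP^1)^n,I/e,\emptyset,\Delta_0)$. Push-forward from $C(k)$ factors through $\cM''/\cM''_\partial$. By Theorem \ref{duality} and Proposition \ref{zero}, it suffices to show that
\begin{equation}\label{injective}
\pi^*:H^n((\PP^1)^n,\cO(-\Delta_0))\to H^n(\Pi,\cO(\lfloor jE\rfloor-\Delta))
\end{equation}
is injective for $1\leq j\leq m$.

The source of \eqref{injective} is Serre dual to $k\omega$. So it is enough that $\pi^*\omega$ be a section of $\Omega^n_\Pi(\Delta-\lfloor jE\rfloor)$. As a logarithmic form for $\Delta_0+I$, the form $\omega$ vanishes along $I$. Hence, along a prime divisor of multiplicity $\ell$ in $\pi^*I$, the order of $\pi^*\omega$ is at least $\ell-1$. If $\ell\geq1$, then $\ell-1\geq\lfloor j\ell/e\rfloor$ because $j<e$. If $\ell=0$ and there is a pole, the divisor dominates a face, since the log canonical centers of a normal crossings pair are its strata. The generic point of a face is not in a bad stratum, so the divisor belongs to $\Delta$.
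\end{proof}

\begin{proof}[Proof of Theorem \ref{moving}]
The element ${\rm id}$ is closed in $\cM'/\cM'_\partial$. By Lemmas \ref{translate} and \ref{avoid}, ${\rm id}=\mu+\nu+\partial h$ with $\mu\in\cM''$, $\nu\in\cM'_\partial$ and $h\in\cM'$. By Lemma \ref{pullback}, $z=\mu^*z+\nu^*z+\partial(h^*z)$, and the first two terms lie in $C_nZ(k)$.
\end{proof}

\section{Additive Chow groups of projective schemes}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z=Z_r(X\times\Gm)$. By Lemma \ref{divisible}, Theorem \ref{moving} and Lemma \ref{witt},
$$TCH_r(X,n+1;m)=\bigoplus_{j=1}^mH_n(CZ)^{(j)}(k).$$
For $r<0$ we have $Z=0$. Let $r\geq0$ and $\cC=\cC_r(X)$. Let $\widetilde{W}=W/\Q[0]$, a direct factor of the ring $W$. Consider the $W$-linear map
$$\cC^+_\Q\otimes\widetilde{W}\to Z,\qquad\gamma\otimes[g]\mapsto[g](\gamma\times\{1\}).$$

This is a local isomorphism. Indeed, let $K$ be the fraction field of $R$. By properness $\cC(R)=\cC(K)$. So the left stalk has as a basis the products $V\times\{\tau\}$, with $V\subset X_K$ integral of dimension $r$ and $\tau\in R\setminus0$. The right stalk embeds in the group of cycles on $(X\times\Gm)_K$. By boundedness, $\tau$ is constant on each component of one of its elements, with value in $R$.

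By Theorem \ref{duality}, Lemma \ref{hdescent} and \eqref{stable}, we obtain for $s\gg n$
\begin{align*}
\Hom_k(H_n(CZ)^{(j)}(k),\Lambda)&=\Ext^n_W(\cC^+_\Q\otimes\widetilde{W},G\tw{j})=\Ext^n(\cC^+_\Q,G)\\
&=\Ext^{n+s}(\widetilde{\Q}[B^s\cC],G)=\varprojlim_\nu\,H_h^{n+s}(B_\nu,\cO)\otimes\Lambda.
\end{align*}
There is no $\varprojlim^1$ term, because the spaces $H^i_h(B_\nu,\cO)$ have finite dimension and so satisfy the Mittag-Leffler condition. By \eqref{lawson} the last group is $\Hom_k(\gr^0_FL_rH_{2r+n}(X),\Lambda)$. All the identifications are natural in $\Lambda$, and Yoneda's lemma gives the theorem.
\end{proof}

\begin{corollary}
$TCH_r(X,1;m)\simeq(CH_r(X)/{\rm alg})\otimes k^m$.
\end{corollary}

\begin{proof}
$L_rH_{2r}(X)$ is the group of cycles modulo algebraic equivalence \cite{F}, which is the same over $k$ and over $\mathbb{C}$. It has Hodge type $(0,0)$.
\end{proof}

Thus additive Chow groups contain the rational Griffiths groups. These can have infinite rank over $\overline{\Q}$, by Schoen \cite{Sch}.

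\begin{corollary}
Let $X$ be smooth, projective and connected of dimension $d$. There are canonical maps
$$TCH^{p+1}(X,n+1;m)\to H^{p-n}(X,\Omega^p_X)^m.$$
They are bijective for $p=0$, for $p\geq d$, and for $p=1$ and $n\geq1$. Moreover $TCH^2(X,1;m)\simeq NS(X)\otimes k^m$. If Suslin's conjecture on Lawson homology holds for $X$, they are bijective for all $n\geq p$.
\end{corollary}

\begin{proof}
Use \eqref{cyclemap}. The cases $p=0$ and $p>d$ are immediate. The case $p=d$ is the Dold--Thom theorem, and $p=1$ is the computation for divisors in \cite{F}. Suslin's conjecture asserts in particular that the cycle map on $L_rH_i(X)$ is bijective for $i\geq d+r$; see \cite{Be}. For $i=2r+n$ this inequality is $n\geq p$.
\end{proof}

For $d\leq2$ the unconditional statements list all the groups.

\section{Holomorphic forms and the Lefschetz standard conjecture}

Let $m=1$, let $X$ be smooth, projective and connected of dimension $d$, and let $r=d-p$ and $n=p$. A generator $V$ of $\cA_p$ has dimension $d$. With $\omega$ as in \eqref{omega}, put
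$$\rho(V)={\rm Tr}_{k(V)/k(X)}(\tau\omega)\in\Omega^p_{k(X)}$$
if $V$ dominates $X$, and $\rho(V)=0$ otherwise. By \cite[Theorem 6.4]{BE} over $k(X)$, the map $\rho$ vanishes on boundaries.

\begin{lemma}\label{regular}
If $\partial z=0$, then $\rho(z)$ is regular on $X$.
\end{lemma}

\begin{proof}
Consider a divisorial valuation of $k(V)$. The form $\tau\omega$ is a logarithmic form multiplied by a function of absolute value $|\tau|/\|x\|$, and $|\tau|^2\leq\|x\|$. So it has at most a logarithmic pole, and it is regular unless $|\tau|=\|x\|=1$, that is, unless the valuation has a center on $V$.

Let the valuation lie over a prime divisor $D\subset X$. Such a center has codimension one in $V$, so it lies on at most one proper face. The residue there is the corresponding form on that face, with the multiplicity prescribed by $\partial$. Traces preserve logarithmic forms and commute with residues. Hence $\rho(V)$ has residue $\pm\rho_D(\partial V)$ along $D$, where $\rho_D$ is the same map over $k(D)$. If instead $V$ maps dominantly to $D$, then $\rho_D(\partial V)=0$ by \cite{BE}. So the residue of $\rho(z)$ is $\pm\rho_D(\partial z)=0$.
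\end{proof}

\begin{lemma}\label{top}
If $p=d$, then $\rho:TCH^{d+1}(X,d+1;1)\to H^0(X,\Omega^d_X)$ is bijective.
\end{lemma}

\begin{proof}
Let $L$ be an ample line bundle. Regard the total space of $L^l$ as a cone, and let $M_l$ be $H_d$ of its complex $CZ_0(k)$. Sections of powers of $L$ act on $M=\bigoplus_{l\geq0}M_l$ by push-forward. By Theorem \ref{duality}, Proposition \ref{zero} and Serre duality,
$$M\simeq\bigoplus_lH^0(X,\Omega^d_X\otimes L^l).$$
This is a torsion-free module of rank one over $\bigoplus_lH^0(X,L^l)$. The formula for $\rho$ defines a homomorphism from $M$ to the torsion-free module of rational sections of the bundles $\Omega^d_X\otimes L^l$.

This homomorphism is not zero. Choose a dense open $X'\subset X$ with a quasi-finite map $x:X'\to\A^d$ that avoids the proper faces. Choose a nonzero section $\tau$ of some $L^l$ that vanishes outside $X'$. The points $\big((b_i^2x_i,b_i)_i,\ \tau\prod b_i\big)$, with $\tau\neq0$ and all $b_i\neq0$, form a closed, bounded, homogeneous and quasi-finite cycle over $P^d$. Its faces are empty and its image is $\tau\omega\neq0$.

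So the homomorphism is injective. By Theorem \ref{moving}, $M_0=TCH^{d+1}(X,d+1;1)$. By Lemma \ref{regular}, $\rho$ embeds it in $H^0(X,\Omega^d_X)$, which has the same finite dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Let $N\subset H^0(X,\Omega^p_X)$ be the span of the forms $\Gamma_*\eta$. We first show that $\Gamma_*\eta$ is in the image of $\rho$. We may assume that $\Gamma$ is integral and dominates $Y$, since otherwise $\Gamma_*\eta=0$. After modifying $Y$ we may assume that $\Gamma\to Y$ is flat. By Lemma \ref{top}, $\eta=\rho(z)$ for an additive cycle $z$ on $Y$. Pull $z$ back to $\Gamma$ and push it forward to $X$. By base change and transitivity of traces, the image of this class is $\Gamma_*\eta$.

Conversely, let $\beta$ be a closed $(d-p,d)$-form on $X(\mathbb{C})$ that is orthogonal to $N$. By Lemma \ref{regular} and Serre duality, it suffices to show that $\int\rho(V)\wedge\beta=0$ for each generator $V$. We may assume that $V$ dominates both $X$ and the cube, for otherwise $\rho(V)=0$. By \eqref{modulus}, $\tau$ is algebraic over $k(x)$. Let $Y$ be a smooth projective model of the $p$-dimensional field $k(\tau,x)$. Then $V$ defines a correspondence $\Gamma\in CH^p(Y\times X)$.

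The form $\tau\omega$ has logarithmic poles on a suitable smooth projective model of $V$, so it is integrable there. By Fubini's theorem,
$$\int_X\rho(V)\wedge\beta=\int_Y\tau\omega\wedge\Gamma^*\beta.$$
Here $\Gamma^*\beta$ is a closed current of type $(0,p)$ on $Y$, hence an antiholomorphic form. It is orthogonal to $H^0(Y,\Omega^p_Y)$ by the choice of $\beta$, so it is zero. This proves that the image of $\rho$ is $N$.

Suppose that the Lefschetz standard conjecture holds for $X$ in degree $p$. Then an algebraic cycle, which we may specialize to $k$, induces an isomorphism $H^{2d-p}(X)\to H^p(X)$. For a smooth linear section $Y$ of dimension $p$, the Gysin map $H^p(Y)\to H^{2d-p}(X)$ is surjective. Their composite is a surjection of Hodge structures, so $N=H^0(X,\Omega^p_X)$.

Finally let $p=2$ and suppose that $N=H^0(X,\Omega^2_X)$. By complex conjugation there are a disjoint union $Y$ of smooth projective surfaces and a cycle of codimension two on $Y\times X$ inducing a surjection $H^2(Y,\cO)\to H^2(X,\cO)$. By a theorem of Charles \cite[Corollary 10 and Remark 11]{Ch}, this implies the Lefschetz standard conjecture for $X$ in degree two.
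\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} Beilinson, A., \emph{Remarks on Grothendieck's standard conjectures}, arXiv:1006.1116.
\bibitem{BCKS} Binda, F., Cao, J., Kai, W., Sugiyama, R., \emph{Torsion and divisibility for reciprocity sheaves and $0$-cycles with modulus}, J. Algebra 469 (2017).
\bibitem{BS} Binda, F., Saito, S., \emph{Relative cycles with moduli and regulator maps}, J. Inst. Math. Jussieu 18 (2019); arXiv:1412.0385.
\bibitem{Bl} Bloch, S., \emph{Algebraic cycles and higher $K$-theory}, Adv. Math. 61 (1986) 267--304.
\bibitem{BE} Bloch, S., Esnault, H., \emph{The additive dilogarithm}, Doc. Math. Extra Vol. (2003) 131--155.
\bibitem{Ch} Charles, F., \emph{Remarks on the Lefschetz standard conjecture and hyperk\"ahler varieties}, arXiv:1002.5011.
\bibitem{De} Deligne, P., \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974) 5--77.
\bibitem{DB} Du Bois, Ph., \emph{Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere}, Bull. Soc. Math. France 109 (1981) 41--81.
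\bibitem{F} Friedlander, E., \emph{Algebraic cycles, Chow varieties, and Lawson homology}, Compositio Math. 77 (1991) 55--93.
\bibitem{FM} Friedlander, E., Mazur, B., \emph{Filtrations on the homology of algebraic varieties}, Mem. Amer. Math. Soc. 110 (1994), no. 529.
\bibitem{GK} Gabber, O., Kelly, S., \emph{Points in algebraic geometry}, J. Pure Appl. Algebra 219 (2015).
\bibitem{HJ} Huber, A., J\"order, C., \emph{Differential forms in the $h$-topology}, Algebr. Geom. 1 (2014); arXiv:1305.7361.
\bibitem{KM} Kai, W., Miyazaki, H., \emph{Suslin's moving lemma with modulus}, Ann. K-Theory 3 (2018); arXiv:1604.04356.
\bibitem{KRT} Khesin, B., Rosly, A., Thomas, R., \emph{A polar de Rham theorem}, Topology 43 (2004).
\bibitem{KoM} Koizumi, J., Miyazaki, H., \emph{A motivic construction of the de Rham--Witt complex}, arXiv:2301.05846.
\bibitem{KL} Krishna, A., Levine, M., \emph{Additive higher Chow groups of schemes}, J. Reine Angew. Math. 619 (2008) 75--140.
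\bibitem{KP1} Krishna, A., Park, J., \emph{Moving lemma for additive higher Chow groups}, Algebra Number Theory 6 (2012), no. 2.
\bibitem{KP2} Krishna, A., Park, J., \emph{De Rham--Witt sheaves via algebraic cycles}, Compositio Math. 157 (2021).
\bibitem{Le} Levine, M., \emph{Smooth motives}, in Motives and algebraic cycles, Fields Inst. Commun. 56 (2009) 175--231.
\bibitem{Lo} Loday, J.-L., \emph{Cyclic homology}, second edition, Springer, Berlin, 1998.
\bibitem{MVW} Mazza, C., Voevodsky, V., Weibel, C., \emph{Lecture notes on motivic cohomology}, Clay Math. Monographs 2, 2006.
\bibitem{P} Park, J., \emph{A Hochschild-cyclic approach to additive higher Chow cycles}, arXiv preprint, February 2008.
\bibitem{R} R\"ulling, K., \emph{The generalized de Rham--Witt complex over a field is a complex of zero-cycles}, J. Algebraic Geom. 16 (2007) 109--169.
\bibitem{RSY} R\"ulling, K., Sugiyama, R., Yamazaki, T., \emph{Tensor structures in the theory of modulus presheaves with transfers}, Math. Z. 300 (2022).
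\bibitem{Sch} Schoen, C., \emph{Complex multiplication cycles on elliptic modular threefolds}, Duke Math. J. 53 (1986) 771--794.
\bibitem{SV} Suslin, A., Voevodsky, V., \emph{Singular homology of abstract algebraic varieties}, Invent. Math. 123 (1996) 61--94.
\bibitem{Z} Zariski, O., \emph{Local uniformization on algebraic varieties}, Ann. of Math. 41 (1940) 852--896.
\end{thebibliography}

\end{document}
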